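\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[T1]{fontenc}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thmnew}{Theorem}
\newtheorem{cornew}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dff}[thm]{Definition}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\FF}{\mathbb F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\fA}{\mathfrak A}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\ext}{{\textstyle\bigwedge}}
\newcommand{\detp}{{\det}'}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\hgt}{ht}
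\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}

\title[Homological torsion in odd dimensions]{Homological torsion at the rate of the $L^2$-torsion in every odd dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every closed arithmetic hyperbolic manifold of simplest type and odd dimension has a tower of finite covers, with injectivity radius tending to infinity, in which homological torsion grows at exactly the rate predicted by the $L^2$-torsion. Here torsion is measured by the alternating product of the orders of the torsion subgroups in integral homology.

Along the same tower the regulators are negligible, and the analytic torsion and the determinants of all coboundary maps converge, after normalization, to their $L^2$-analogues.
\end{abstract}

\maketitle

\section{Introduction}

The torsion in the homology of a closed hyperbolic manifold of odd dimension is expected to grow exponentially in towers of covers, at a rate prescribed by the $L^2$-torsion of hyperbolic space. In this paper we build towers in which this rate is attained, with trivial coefficients and in every odd dimension.

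\subsection{New results}
Let $n=2k+1\geq 3$. The $L^2$-torsion of a closed hyperbolic $n$-manifold $M$ equals $(-1)^kc_n\vol(M)$, where $c_n>0$ \cite{HS}. For instance, $c_3=1/(6\pi)$ and $c_5=31/(45\pi^2)$.

We call $M$ \emph{admissible} if it contains an immersed closed totally geodesic hypersurface and $\pi_1M$ is virtually the fundamental group of a compact special cube complex. Closed arithmetic manifolds of simplest type are admissible \cite{HW12,BW}, so there are examples in every dimension.

\begin{thmnew}\label{thm_hom}
Let $M$ be an admissible manifold of dimension $n=2k+1\geq3$. There is a tower $M\leftarrow M_0\leftarrow M_1\leftarrow\cdots$ of connected oriented finite covers with $\inj(M_i)\to\infty$ and
\[\lim_{i\to\infty}\frac1{\vol(M_i)}\sum_{j=0}^n(-1)^{j-k}\log|H_j(M_i,\ZZ)_\tors|=c_n.\]
\end{thmnew}

Dropping the negative terms gives the following.

\begin{cornew}\label{cor}
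Along this tower,
\[\liminf_{i\to\infty}\frac1{\vol(M_i)}\sum_{j\equiv k\ (\mathrm{mod}\ 2)}\log|H_j(M_i,\ZZ)_\tors|\geq c_n.\]
In particular, if $n=5$ then
\[\liminf_{i\to\infty}\frac{\log|H_2(M_i,\ZZ)_\tors|}{\vol(M_i)}\geq\frac{31}{45\pi^2}.\]
\end{cornew}

The two known obstacles to such a statement are small eigenvalues and large regulators, and we remove both. Let $R_j(N)$ be the covolume of $H_j(N,\ZZ)/\tors$ for the inner product dual to the one on harmonic forms. Normalize the Ray--Singer torsion by $\log T_{\rm an}=\frac12\sum_j(-1)^{j+1}j\log\detp\Delta_j$.

\begin{thmnew}\label{thm_an}
The tower in Theorem \ref{thm_hom} can be chosen so that moreover
\[\frac{\log T_{\rm an}(M_i)}{\vol(M_i)}\to(-1)^kc_n\qquad\text{and}\qquad\frac{\log R_j(M_i)}{\vol(M_i)}\to0\quad\text{for all }j.\]
In addition, $M_0$ has a triangulation such that, for every $j$, the coboundary maps $d^j$ of the lifted triangulations satisfy
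\[\frac{\log\detp d^j(M_i)}{\deg(M_i\to M_0)}\to\log{\det}_{\rm FK}\,d^j(\widetilde M_0).\]
\end{thmnew}

Here $\detp$ of a matrix is the product of its non-zero singular values, and $\det_{\rm FK}$ is the Fuglede--Kadison determinant.

These results fall short of the conjectures recalled below in two ways. The tower is specially constructed, and its covers need not be regular or congruence. Also, for $n\geq5$ we do not prove that the degrees $j\neq k$ are negligible.

The proof has three steps. We first cut the manifold along a totally geodesic hypersurface $S$ of small relative volume. This opens a spectral gap in all degrees, which strong convergence passes on to finite covers. All small eigenvalues then come from a single gluing determinant, attached to a Lagrangian subspace in the middle cohomology of the boundary. Next we compute the $L^2$-version of this Lagrangian on the sphere at infinity, and deduce that it is far from preserving any isotropic subspace. Finally, we use this expansion property and invariant theory to reglue many copies of the cut manifold so that the gluing determinant is not small.

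\subsection{Volume and torsion}
Bader, Gelander and Sauer \cite{BGS} proved that $\log|H_j(M,\ZZ)_\tors|\leq C_n\vol(M)$ when $n\geq4$. By Corollary \ref{cor}, in odd dimensions this order of growth persists when the injectivity radius tends to infinity.

Our starting point was Petri's bound on torsion in terms of the diameter \cite{Pet}, whose sharpness he derives from a conjecture of Bergeron and Venkatesh \cite{BV}. For congruence towers, that conjecture predicts growth at rate $c_n$ in degree $k$ and at rate $0$ in the other degrees. L\"uck \cite{Luc13} made the corresponding conjectures, for homological and for analytic torsion, along regular towers. In dimension $3$, L\^e \cite{Le18} proved that $c_3$ is an upper bound for the rate and conjectured that it is attained.

\subsection{Small eigenvalues}
Bergeron and Venkatesh proved the analogue of Theorem \ref{thm_hom} for strongly acyclic coefficient systems, for which the Laplacians have a uniform gap (see also \cite{ABB}). With trivial coefficients there is no gap in degrees $k$ and $k+1$, and we know of no result in the literature that gives the limit in this case.

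Exponential growth is known in abelian towers \cite{SW,Le14} and in certain exhausting towers of $3$-manifolds \cite{Liu}, without control on the injectivity radius. Some hypothesis is needed. Brock and Dunfield \cite{BD} found homology spheres that Benjamini--Schramm converge to $\HH^3$, and Guo \cite{Guo} found cofinal towers of cusped $3$-manifolds without any torsion. Kammeyer \cite{Kam} recently showed that determinants need not converge along regular towers, even for the Heisenberg group.

\subsection{Sources of the method}
The finite models in Section \ref{sec_strong} are essentially those of Gao, Kunnawalkam Elayavalli, Manzoor and Patchell \cite{GKMP}, who extended work of Magee and Thomas \cite{MT}. Passing spectral gaps to covers by strong convergence goes back to Hide and Magee \cite{HM}. The flow in Lemma \ref{lem_gap} is a standard tool in $L^p$-cohomology \cite{Pan}. The function minimized in Section \ref{sec_glue} is a variant of Gurvits' capacity \cite{Gur}, and the principle that expansion bounds capacity appears in \cite{KLR}. Invariant theory is applied to contractions of tensors in a similar spirit in \cite{AMN}.

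\section{Background material}

Throughout, $n=2k+1\geq 3$, $M$ is a closed oriented hyperbolic $n$-manifold and $G=\pi_1M$. Triangulations are smooth and are lifted to all covers. We write $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$ for the operator, trace and Hilbert--Schmidt norms.

\subsection{Determinants and torsion}\label{sec_det}
Let $E$ be a finite-dimensional unitary representation of $G$, or else $\ell^2G$. In the second case $\dim$ and $\detp$ stand for the von Neumann dimension and the Fuglede--Kadison determinant. For the simplicial cochain complex with coefficients in $E$, set
\[\ell_j(M;E)=\log\detp d^j,\qquad \tau(M;E)=\sum_j(-1)^{j-k}\ell_j(M;E).\]
We omit $E$ when it is $\CC$. The complex $C^*(M;\ell^2G)$ has no reduced cohomology, it is of determinant class, and
\begin{equation}\label{eq_l2}
\tau(M;\ell^2G)=c_n\vol(M),
\end{equation}
see \cite[Chapter 3]{Luc02}. One half of the approximation of determinants always holds \cite[Section 3]{Le18}:

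\begin{lem}\label{lem_usc}
For every $\gamma>0$ there is an $R$ such that all finite covers $N\to M$ with $\inj(N)\geq R$ satisfy
\[\frac{\ell_j(N)}{\vol(N)}\leq\frac{\ell_j(M;\ell^2G)}{\vol(M)}+\gamma\quad\text{for all }j.\]
\end{lem}

The Whitney map $w$, built from a smooth partition of unity, is a local chain map from cochains to smooth forms and a right inverse to integration. On a closed manifold, $w$ followed by harmonic projection is an isomorphism from harmonic cochains to harmonic forms \cite{Dod}. By local estimates, this map and its inverse are bounded independently of the cover and of $E$. We also recall that on $\HH^{2k}$ the Hodge Laplacian is invertible in all degrees other than $k$ \cite{Don}.

The \emph{height} $\hgt(U)\geq1$ of a subspace $U\subset\CC^m$ defined over $\QQ$ is the covolume of $U\cap\ZZ^m$. If $A$ is a symmetric integer matrix that preserves $U$, then
\begin{equation}\label{eq_height}
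\detp(A|_U)\geq1\qquad\text{and}\qquad\hgt(U\cap\ker A)\leq\detp(A|_U)\hgt(U).
\end{equation}
Indeed, $\detp(A|_U)$ is a positive integer, and the ratio of the two sides of the second inequality is the covolume of the integer lattice $A(U\cap\ZZ^m)$.

Let $\Delta_j$ be the simplicial Laplacian of a cover $N$, and let $R^c_j(N)$ be the covolume of the projection of the integral $j$-cycles to $\ker\Delta_j$. Then \cite[Section 2]{BV}
\begin{equation}\label{eq_reg}
\tau(N)=\sum_j(-1)^{j-k}\left(\log|H_j(N,\ZZ)_\tors|-\log R^c_j(N)\right).
\end{equation}
The projected lattice contains the lattice of integer points of $\ker\Delta_j$ and is contained in its dual. Hence
\begin{equation}\label{eq_regbound}
|\log R^c_j(N)|\leq\log\hgt(\ker\Delta_j).
\end{equation}

\subsection{Special groups}
The following is due to Haglund and Wise \cite{HW08}, except for the statement on products, which is due to Minasyan \cite{Min}.

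\begin{thm}\label{thm_special}
A virtually compact special hyperbolic group virtually embeds in a finitely generated right-angled Artin group. Its quasiconvex subgroups are virtual retracts. Quasiconvex subgroups, and products of two of them, are closed in the profinite topology.
\end{thm}

In an admissible manifold, separability lets us embed a two-sided totally geodesic hypersurface in a finite cover, and a virtual retraction makes it homologically non-trivial. So we can fix, once and for all, an oriented finite cover $M_0$ whose fundamental group embeds in a right-angled Artin group, together with a connected, embedded, cooriented, non-separating totally geodesic hypersurface $S_0\subset M_0$. We triangulate $M_0$ so that $S_0$ is a subcomplex. The letter $C$ denotes constants that depend only on these data.

\subsection{Strong convergence}\label{sec_strong}
Let $\lambda$ be the regular representation of a countable group $\Gamma$. A sequence of unitary representations $E_i$ of $\Gamma$ is \emph{asymptotically tempered} if
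\[\limsup_i\|E_i(x)\|\leq\|\lambda(x)\|\quad\text{for all }x\in\CC\Gamma.\]
Equivalently, it defines a $*$-homomorphism from $C^*_r(\Gamma)$ to the algebra $\mathcal Q$ of bounded sequences of operators modulo null sequences. The inequality then also holds for matrices over $\CC\Gamma$. The property is preserved by restriction to subgroups and by induction from subgroups of finite index.

Linear groups, and so subgroups of right-angled Artin groups, are exact \cite{GHW}. For an exact group $\Gamma$ and finitely many bounded sequences of operators $x_g=(x_{g,i})_i$ we have \cite{BO}
\begin{equation}\label{eq_exact}
\limsup_i\Big\|\sum_g\lambda(g)\otimes x_{g,i}\Big\|=\Big\|\sum_g\lambda(g)\otimes x_g\Big\|_{C^*_r(\Gamma)\otimes_{\min}\mathcal Q}.
\end{equation}

\begin{dff}
A \emph{model of defect $\eta$} for $\Gamma$ is a finite $\Gamma$-set $X$ with a subrepresentation $E\subset\CC^X$ such that $E^\perp$ is spanned by the indicator functions of a family of non-empty sets $A\subset X$ with
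\[\sum_A(1+\log|A|)\leq\eta|X|.\]
\end{dff}

Such an $E$ is defined over $\QQ$. By Hadamard's inequality,
\begin{equation}\label{eq_defect}
\dim E^\perp+\log\hgt(E^\perp)\leq\eta|X|.
\end{equation}
Restriction and induction preserve the defect, and defects add under tensor products.

The next statement is implicit in \cite{GKMP}. We include a proof because we need to keep track of the defect.

\begin{prp}\label{prp_models}
Every subgroup of a finitely generated right-angled Artin group has models $(X_i,E_i)$ with defects tending to $0$ such that $(E_i)$ is asymptotically tempered.
\end{prp}

\begin{proof}
Call a group with such models good. Free groups of finite rank are good by the theorem of Bordenave and Collins \cite{BC}, with $E_i$ the orthogonal complement of the constants. Subgroups and finite index overgroups of good groups are good. A product of two good exact groups is good as well: take $E_i\otimes E'_j$, let $i\to\infty$ first, and then use \eqref{eq_exact} as $j\to\infty$.

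We now induct on the number of vertices. A right-angled Artin group has the form
\[A=A'*_H(H\times\ZZ)=\FF\rtimes A',\]
where $A'$ has one vertex fewer, $H$ is a retract of $A'$, and $\FF$ is free on $A'/H$. As $A'$ is residually finite, $H$ is the intersection of a decreasing sequence of finite index subgroups $H_j$. Let $\FF_j$ be free on $A'/H_j$. The group $\FF_j\rtimes A'$ is virtually the product of $\FF_j$ and a subgroup of $A'$, so it is good. By a diagonal argument, it suffices to show that the regular representations $\lambda_j$ of these quotients of $A$ are asymptotically tempered.

Let $\pi$ be the representation of $A$ in $\mathcal Q$ that they define. The map $\FF\to\FF_j$ is eventually injective on every finitely generated subgroup, so $\pi|_\FF$ is weakly contained in the regular representation. Let $\lambda'$ be the regular representation of $A'=A/\FF$. By Fell's absorption principle and \eqref{eq_exact},
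\[\limsup_j\|\lambda_j(x)\|=\limsup_j\|(\lambda'\otimes\lambda_j)(x)\|=\|(\lambda'\otimes\pi)(x)\|.\]
Since $\lambda'\otimes\pi$ is induced from $\pi|_\FF$, the last norm is at most $\|\lambda(x)\|$.
\end{proof}

Finally, $C^*_r(G)$ has a unique tracial state \cite{dlH}. So the normalized characters of an asymptotically tempered sequence of finite-dimensional representations of $G$ tend to $0$ at every $g\neq1$.

\subsection{Invariants and Mahler measure}
We will use the following result of Franks and Walter \cite[Theorem 1.1 and Proposition 3.1]{FW}, which can also be deduced from earlier work of Zhang.

\begin{thm}\label{thm_fw}
Let a connected complex reductive group act rationally on a finite-dimensional Hermitian space, with a maximal compact subgroup acting unitarily. Let $v$ be a unit vector such that $\langle\xi v,v\rangle=0$ for all $\xi$ in the Lie algebra, and let $v_m$ be the orthogonal projection of $v^{\otimes m}$ to the invariant vectors. Then $\limsup_m\|v_m\|^{1/m}=1$.
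\end{thm}

\begin{lem}\label{lem_mahler}
Let $f\neq0$ be a constant multiple of a polynomial with rational coefficients, of degree at most $d_l$ in the variable $z_l$, and let $\gamma>0$. There are integers $a_l$ such that for all large primes $p$,
\[\frac1{p-1}\sum_{\zeta^p=1,\ \zeta\neq1}\log|f((\zeta^{a_l})_l)|\geq\log\max_{|z_l|=1}|f|-\sum_ld_l\log2-\gamma.\]
\end{lem}

\begin{proof}
By Mahler's inequality, the mean of $\log|f|$ over the torus is at least $\log\max|f|-\sum d_l\log2$. By Lawton's theorem \cite{Law}, this mean is a limit of the means of specializations $f((t^{a_l})_l)$ over the circle. For a rational polynomial in one variable, the averages over roots of unity, with zeros omitted, converge to the mean \cite[Lemma 21.8]{Sch}. For large $p$ no primitive $p$-th root of unity is a zero, and the term $\zeta=1$ does not affect the limit.
\end{proof}

\section{Cutting}\label{sec_cut}

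Let $M$ be a finite cover of $M_0$ and let $S\subset M$ be a non-empty union of components of the preimage of $S_0$. Cutting $M$ along $S$ gives a compact manifold $W$, possibly disconnected, with $\partial W=S^+\sqcup S^-$.

Let $\widetilde W$ be $\HH^n$ cut along the preimage of $S$. We call its components \emph{chambers} and its boundary components \emph{walls}. Different chambers are at infinite distance from each other. A chamber $Y$ is convex and its stabilizer acts cocompactly on it. The walls of $Y$ cut off open round discs with disjoint closures from the sphere $\partial\HH^n$, and the complement of these discs is the limit set of the stabilizer. The limit set has measure zero, and balls in $Y$ grow at an exponential rate less than $2k$ \cite{Sul,Tuk}. Normal geodesics identify each wall conformally with its disc, and we use the letter $D$ for both. In dimension $2k$, the $L^2$-norm and the Hodge star on $k$-forms are conformally invariant.

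Let $\cH(E)$ be the space of harmonic $k$-forms on $\partial W$ with coefficients in $E$, and let $\Pi$ be the orthogonal projection onto it. The boundary orientation gives a self-adjoint involution $J=i^{k^2}*$. Restriction to $\partial W$ followed by $\Pi w$ defines a map $r$ from the harmonic $k$-cochains of $W$ to $\cH(E)$. We write $\cL(E)$ for its image, $P$ for the orthogonal projection onto $\cL(E)$, and $\Theta=2P-1$ on $\cH(E)$.

Until Section \ref{sec_finite} we take $E=\ell^2G$. Then $\cH=\bigoplus_D\cH_D$, where $\cH_D$ consists of the closed and coclosed $L^2$ forms of degree $k$ on $D$.

\subsection{The spectral gap}

\begin{lem}\label{lem_gap}
The simplicial Laplacians of $W$ and $\partial W$ are invertible in all degrees other than $k$. The map $r$ is injective and has closed image.
\end{lem}

\begin{proof}
All homology and cohomology in this proof is unreduced. We first show that $H^j(W)=0$ for $j\geq k+1$.

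Place a limit point of a chamber $Y$ at $\infty$ in the upper half space. The upward vertical flow $\varphi_s$ of unit speed preserves $Y$ for $s\geq0$. It is $1$-Lipschitz and shrinks horizontal vectors by $e^{-s}$. Let $\iota$ denote contraction with its generator. For a form $\omega$ on $Y$, put $N(\omega)^2=\sum_\sigma\sup_\sigma|\omega|^2$, where $\sigma$ runs over the simplices.

Let $\omega$ be the Whitney form of an $\ell^2$ cocycle of degree $j$. The image under $\varphi_s$ of a simplex meets boundedly many simplices. Each simplex meets $O(e^{\delta s})$ such images, for some $\delta<2k$. Since $\iota\omega$ is horizontal of degree $j-1\geq k$,
\[N(\varphi_s^*\iota\omega)^2=O\big(e^{(\delta-2k)s}\big)N(\omega)^2.\]
So $\beta=-\int_0^\infty\varphi_s^*\iota\omega\,ds$ has $N(\beta)=O(N(\omega))$. As $\varphi_s^*\omega\to0$ uniformly, $\beta$ is a primitive of $\omega$. Integrating it over simplices gives an $\ell^2$ primitive of the cocycle.

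The same argument applies to walls, with $\delta=2k-1$. So $H^j(\partial W)=0$ for $j\geq k+1$, and hence $H^j(W,\partial W)=0$ for $j\geq k+2$. By Poincar\'e--Lefschetz duality, $H_j(W)=H_j(\partial W)=0$ for $j\leq k-1$ and $H_j(W,\partial W)=0$ for $j\leq k$. A Laplacian $\Delta_j$ is invertible if cohomology vanishes in degrees $j$ and $j+1$, or if homology vanishes in degrees $j$ and $j-1$. This proves the first claim.

It also shows that the relative Laplacian is invertible in degree $k$. So $H^k(W,\partial W)=0$ and $H^{k+1}(W,\partial W)$ is Hausdorff. The second claim follows from the exact sequence of the pair.
\end{proof}

Let $\fA$ be the norm closure of the $G$-equivariant, locally compact operators of finite propagation on the sum of the $\ell^2$ cochains of $\widetilde W$ and $\partial\widetilde W$ and the $L^2$ forms on $\partial\widetilde W$. It contains $w$ and the coboundary maps. By the finite propagation speed of the wave equation, it also contains $f(\Delta)$ for the Hodge Laplacian $\Delta$ and every $f\in C_0[0,\infty)$.

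The non-zero spectrum of a Laplacian in degree $k$ lies in the spectra in degrees $k\pm1$. So $\Pi$, and the projection $\Pi_W$ to the harmonic $k$-cochains of $W$, belong to $\fA$. We extend operators by zero on orthogonal complements. Then $r\in\fA$, and
\begin{equation}\label{eq_P}
P=r(r^*r+1-\Pi_W)^{-1}r^*\in\fA.
\end{equation}
In particular, $\Pi$ and $\Theta$ are norm limits of equivariant operators of finite propagation.

\subsection{The Lagrangian at infinity}
Fix a chamber $Y$, and let $\cH_Y$ and $\cL_Y$ be the corresponding summands of $\cH$ and $\cL$. We regard $\cH_Y$ as a space of $L^2$ forms on the sphere. Let $B$ be the self-adjoint involution on $L^2$ forms of degree $k$ on the sphere that equals $1$ on closed forms and $-1$ on coclosed forms. This is the Beurling--Ahlfors operator of \cite{DS,IM}, and it anticommutes with $J$. Write $s_D$ for the reflection in $\partial D$.

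\begin{lem}\label{lem_theta}
For any round disc $D$ and any $x\in\cH_D$, extended by zero, $Bx=s_D^*x$. Moreover, $\Theta=B$ on $\cH_Y$. In particular, $\Theta J=-J\Theta$ and the diagonal blocks $\cH_D\to\cH_D$ of $\Theta$ vanish.
\end{lem}

\begin{proof}
We will use the following fact twice. If $\beta$ is a smooth $(k-1)$-form on $\overline D$ whose pullback to $\partial D$ vanishes, then $d\beta\perp\cH_D$. Indeed, cutting $\beta$ off near $\partial D$ exhibits $d\beta$ as an $L^2$-limit of differentials of compactly supported forms.

For a smooth $(k-1)$-form $\beta$ on the sphere, this fact gives
\[\int(x+s_D^*x)\wedge d\beta=\int_Dx\wedge d(\beta-s_D^*\beta)=0.\]
So $x+s_D^*x$ is closed. Applying this to $*x$ shows that $x-s_D^*x$ is coclosed. Hence $Bx=s_D^*x$. As the limit set is null, $B$ preserves $\cH_Y$ and commutes with $\Pi$. Let $\cL'$ be its fixed space in $\cH_Y$. Then $J\cL'$ is the orthogonal complement of $\cL'$ in $\cH_Y$, and the forms $\Pi\,d\beta$ with $\beta$ smooth are dense in $\cL'$.

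Extend such a $\beta$ smoothly to the closed ball model. In the hyperbolic metric, $d\beta$ and its derivatives are $O(e^{-k\rho})$ at distance $\rho$ from the origin. By the growth bound, $d\beta$ defines an $\ell^2$ cocycle on $Y$. The restrictions of $\beta$ to a wall and to its disc have the same pullback to their common boundary. So the two restrictions of $d\beta$ have the same harmonic part. This shows that $\cL'\subset\cL_Y$.

By Stokes' theorem, $\int_{\partial Y}\omega\wedge\overline{\omega'}=0$ for Whitney forms $\omega,\omega'$ of $\ell^2$ cocycles of degree $k$; the error from cutting off at infinity tends to zero because $\omega\wedge\overline{\omega'}$ is integrable. Hence $\cL_Y\perp J\cL_Y\supset J\cL'$, and so $\cL_Y=\cL'$.
\end{proof}

For a set $K\subset\partial\widetilde W$, let $\chi_K$ denote multiplication by its indicator function.

\begin{lem}\label{lem_irr}
The operators $\Theta$ and $\chi_D$, where $D$ runs over the walls of $Y$, act irreducibly on $\cH_Y$.
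\end{lem}

\begin{proof}
Identify the sphere with $\RR^{2k}\cup\{\infty\}$, with $\infty$ on the boundary of one disc. The other discs are then Euclidean balls. Let $R_e$ be the action on $\ext^k\CC^{2k}$ of the reflection in $e^\perp$.

By Lemma \ref{lem_theta}, $B$ sends the constant form $v$ on a ball with centre $p$ and radius $t$ to the form $t^{2k}|u-p|^{-2k}R_{u-p}v$ outside that ball. Since $B$ is self-adjoint, the mean value property gives
\begin{equation}\label{eq_kernel}
(Bx)(p)=\kappa\int_D|u-p|^{-2k}R_{u-p}\,x(u)\,du\qquad(x\in\cH_D,\ p\notin\overline D),
\end{equation}
with a constant $\kappa>0$.

Let $A=\bigoplus A_D$ be a bounded operator that commutes with $\Theta$. For each finite limit point $p$, choose discs $D_i$ shrinking to $p$ such that the compressions of $A_{D_i}$ to the constant forms converge to a matrix $A(p)$. If $x\in\cH_D$ and $p\notin\overline D$, then $Bx$ is asymptotically constant on $D_i$. So
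\begin{equation}\label{eq_comm}
(BA_Dx)(p)=A(p)(Bx)(p).
\end{equation}
Now let $D$ run through the discs chosen for a limit point $q\neq p$, and let $x$ be constant. The kernel in \eqref{eq_kernel} is asymptotically constant on these discs, and we obtain
\[R_{p-q}A(q)=A(p)R_{p-q}.\]

The limit set contains a line, with direction $e$ say. As $q\to\infty$ along it, $A(q)\to R_eA(p)R_e$. So $A(p)$ does not depend on $p$. The limit set also contains a round sphere of codimension one, so $p-q$ takes all directions. Since $\ext^k\CC^{2k}$ is an irreducible representation of $O(2k)$, $A(p)$ is a scalar $z$.

By \eqref{eq_comm}, the form $B(A_D-z)x$ vanishes on the boundary of any bounded disc $D'\neq D$. Its coefficients are harmonic functions outside $\overline D$. So it vanishes on $D'$, and then everywhere. Hence $A=z$.
\end{proof}

\subsection{Approximating the Hodge star}
For a finite index normal subgroup $G'\lhd G$, we call the $G'$-orbits of walls \emph{labels}. They are the boundary components of $\widetilde W/G'$. A label $b$ gives a projection $\chi_b$. The next proposition upgrades Lemma \ref{lem_irr} to a statement about operator norms.

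\begin{prp}\label{prp_star}
\begin{enumerate}
\item For every $\varepsilon>0$ there is a $G'$ such that $\|\chi_b\Theta\chi_b\|<\varepsilon$ for all labels $b$.
\item There are a $G'$ and a non-commutative polynomial $a$ in $\Theta$ and the $\chi_b$ such that $\|a-J\|<1/2$ on $\cH$.
\end{enumerate}
Both properties persist when $G'$ is made smaller.
\end{prp}

\begin{proof}
The last sentence is clear. Let $0<\eta<1/10$. Choose an equivariant operator $\Theta'$ of finite propagation $R$ with $\|\Theta-\Theta'\|\leq\eta$. By Lemma \ref{lem_theta} we may assume that $\chi_D\Theta'\chi_D=0$ for all walls $D$. Call a pair of distinct walls \emph{close} if their distance is at most $R$. There are finitely many $G$-orbits of close pairs. As wall stabilizers are separable, we can choose $G'$ so that close walls have different labels. Then $\chi_b\Theta'\chi_b=0$, which proves (1).

For (2), let $\cA$ be the $C^*$-algebra on $\cH$ generated by $\Theta$ and the $\chi_b$ for all $G'$. It is normalized by $G$. It suffices to find an element of $\cA$ within $4\eta$ of $J$. For a close pair, let $K(D,D')$ be the compact set of points of $D'$ within distance $R$ of $D$. Let $K$ be the union of these sets over representatives of the $G$-orbits of close pairs.

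\medskip
\emph{Step 1: there are a finite index $G_1\lhd G$ and an $A\in\cA$ such that $\|A\|\leq1$ and $\|(A-J)\Pi\chi_{G_1K}\|\leq\eta$.}

By Lemma \ref{lem_irr}, $J$ lies in the von Neumann algebra generated by $\Theta$ and the $\chi_D$. The operator $\Pi\chi_K$ is compact. So Kaplansky's density theorem gives a self-adjoint polynomial $f$ with
\[\|(f(\Theta,\chi_{D_1},\dots,\chi_{D_l})-J)\Pi\chi_K\|\leq\eta/6.\]
Replace $\Theta$ and $\Pi$ by equivariant operators of finite propagation. We do this so accurately that $(f-J)\Pi$ changes by at most $\eta/6$, whichever projections are substituted for the $\chi_{D_i}$. When the new expression is applied to forms supported in $K$, all intermediate results are supported in a fixed compact set $K'$.

By separability, choose $G_1$ so that the $G_1$-translates of $K'$ are disjoint and $G_1D_i\cap K'=D_i\cap K'$ for all $i$. Substitute $\chi_{G_1D_i}$ for $\chi_{D_i}$. On forms supported in $G_1K$, the resulting operator is an orthogonal sum of translates of the previous one. Hence $A_0=f(\Theta,\chi_{G_1D_1},\dots,\chi_{G_1D_l})$ satisfies
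\[\|(A_0-J)\Pi\chi_{G_1K}\|\leq\eta/2.\]
Put $A=\phi(A_0)$, where $\phi(t)=\max(-1,\min(1,t))$. We have $|\phi(t)\mp1|\leq|t\mp1|$, and $J$ commutes with $\Pi\chi_{G_1K}$. So the bound $\eta/2$ holds for $A$ on each eigenspace of $J$, which completes Step 1.

\medskip
\emph{Step 2: there is a $G'\subset G_1$ such that close pairs with the same pair of labels lie in the same $G_1$-orbit.}

There are finitely many $G_1$-orbits of close pairs, so it suffices to tell two of them apart. The labels of $G_1$ already do this, unless the orbits have representatives $(D,D')$ and $(D,gD')$ with $g\in G_1$. In that case $g\notin HH'$, where $H$ and $H'$ are the stabilizers of $D$ and $D'$ in $G_1$. By Theorem \ref{thm_special} we can choose $G'$ with $g\notin HH'G'$. If some translate $\gamma(D,gD')$ with $\gamma\in G_1$ had the same labels as $(D,D')$, we would get $\gamma\in HG'$ and $\gamma g\in H'G'$. This contradicts the choice of $G'$.

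\medskip
\emph{Step 3: assembling the pieces.}

Given labels $b$ and $b'$, Step 2 provides a $g_{bb'}\in G$ such that $K(D,D')\subset g_{bb'}G_1K$ for all close pairs with these labels. Define
\[A_b=\sum_{b'}\chi_{b'}\,g_{bb'}Ag_{bb'}^{-1}\,\chi_{b'}\in\cA.\]
This is a contraction. The image of $\chi_{b'}\Theta'\chi_b$ is supported in $g_{bb'}G_1K$, so Step 1 gives $\|(A_b-J)\Pi\Theta'\chi_b\|\leq\eta(1+\eta)$. Hence $\|(A_b-J)\Theta\chi_b\|\leq4\eta$. Because $\Theta J\Theta=-J$, we conclude that
\[\Big\|J+\sum_b\chi_b\Theta A_b\Theta\chi_b\Big\|=\max_b\|\chi_b\Theta(A_b-J)\Theta\chi_b\|\leq4\eta.\qedhere\]
\end{proof}

\subsection{Finite-dimensional coefficients}\label{sec_finite}
Let $V(E)$ be the space of harmonic $k$-forms on $S$ with coefficients in $E$. Then $\cH(E)=V(E)\oplus V(E)$, and the involution on $\cH(E)$ is $J\oplus-J$, where $J$ now refers to the orientation of $S^+$. If $E$ is finite-dimensional, duality gives $\cL(E)^\perp=(J\oplus-J)\cL(E)$. In particular $\dim\cL(E)=\dim V(E)$. Let $\alpha^\pm:\cL(E)\to V(E)$ be the two projections. The \emph{gluing determinant} is
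\[Z(E)=|\det(\alpha^+-\alpha^-)|,\]
computed in orthonormal bases.

\begin{lem}\label{lem_transfer}
Let $E_i$ be finite-dimensional unitary representations of $G$ whose normalized characters tend to $0$ at all $g\neq1$. Suppose that their restrictions to every chamber stabilizer are asymptotically tempered. Then the following hold.
\begin{enumerate}
\item Let $f$ be a polynomial in $\Theta$, the Hodge star and the projections to the components of $\partial W$. Then $\limsup_i\|f\|_{\cH(E_i)}\leq\|f\|_{\cH(\ell^2G)}$.
\item For $j\neq k$ we have $\ell_j(M;E_i)/\dim E_i\to\ell_j(M;\ell^2G)$.
\item If $i$ is large and $Z(E_i)\neq0$, then $H^*(M;E_i)=0$ and
\[\frac{\ell_k(M;E_i)}{\dim E_i}\geq\ell_k(M;\ell^2G)+\frac{\log Z(E_i)}{\dim E_i}-C\vol(S).\]
\end{enumerate}
\end{lem}

\begin{proof}
Choose fundamental domains in the chambers. An equivariant, locally compact operator of finite propagation then becomes an element of $\bigoplus_\Gamma\CC\Gamma\otimes\mathcal K$. Here there is one chamber stabilizer $\Gamma$ for each component of $W$, and $\mathcal K$ denotes the compact operators. Substituting $E_i$ for the regular representation gives the corresponding operator with coefficients in $E_i$. By hypothesis, this extends to a $*$-homomorphism from $\fA$ to bounded sequences modulo null sequences.

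This homomorphism sends $w$, the coboundaries and the $C_0$-functions of the Hodge Laplacian to their counterparts. So for large $i$, the simplicial Laplacians of $W$ and $\partial W$ and the Hodge Laplacian of $\partial W$ are uniformly invertible in degrees other than $k$. It follows that $\Pi$, $\Pi_W$ and $r$ are sent to their counterparts, and that $r^*r+1-\Pi_W$ is uniformly invertible. By \eqref{eq_P}, $P$ is also sent to its counterpart. This proves (1).

Now consider the exact sequence
\begin{equation}\label{eq_MV}
0\to C^*(M;E)\to C^*(W;E)\to C^*(S;E)\to0,
\end{equation}
whose last map is the difference of the two restrictions. Take for $E$ any Hilbert space ultraproduct of the $E_i$. The cohomology of $W$ and $S$ is then concentrated in degree $k$, so $H^j(M;E)=0$ for $j\neq k,k+1$. Approximate null vectors of a Laplacian would give a null vector in such an ultraproduct. So in these degrees the Laplacians of $M$ with coefficients in $E_i$ are uniformly invertible for large $i$. Hence, for $j\neq k$, the non-zero singular values of $d^j$ stay away from $0$. The normalized spectral measures converge, because the characters do. This proves (2).

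The gaps for $W$, $S$ and $r$ show in the same way that
\[\Phi(E)=\tau(W;E)-\tau(S;E)+\log\detp r\]
satisfies $\Phi(E_i)/\dim E_i\to\Phi(\ell^2G)$.

Suppose that $i$ is large and $Z(E_i)\neq0$. Then $H^k(W;E_i)\to H^k(S;E_i)$ is an isomorphism and $H^*(M;E_i)=0$. So the long exact sequence of \eqref{eq_MV} consists of this single map. The same is true of the weakly exact sequence for $\ell^2G$, and there all three complexes are of determinant class. In both cases, the sum formula for torsion \cite[Theorem 3.35(1)]{Luc02} gives
\[\big|\tau(M;E)-\Phi(E)-\log\detp(\alpha^+-\alpha^-)\big|\leq C\vol(S)\dim E.\]
The error has two sources. The maps in \eqref{eq_MV} fail to be partial isometries only by a factor $\sqrt2$ on the simplices of $S$. Also, the simplicial and the Hodge norm on $H^k(S;E)$ differ by a bounded factor.

For $E=\ell^2G$ we have $\log\detp(\alpha^+-\alpha^-)\leq C\vol(S)$, since this operator has norm at most $2$. Therefore
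\[\frac{\tau(M;E_i)}{\dim E_i}\geq\tau(M;\ell^2G)+\frac{\log Z(E_i)}{\dim E_i}-C\vol(S)\]
for large $i$. Together with (2), this proves (3).
\end{proof}

\section{Regluing}\label{sec_glue}

This section is finite-dimensional linear algebra. Let $V=\bigoplus_eV_e$ be an orthogonal sum of Hermitian spaces, of total dimension $h\geq1$. An operator is \emph{block diagonal} if it preserves every $V_e$. Let $J$ be a block diagonal self-adjoint involution, and let $\cL\subset V\oplus V$ satisfy $\cL^\perp=(J\oplus-J)\cL$. Define $P$, $\Theta$ and $\alpha^\pm$ as before.

A tuple $u=(u_e)$ of $m\times m$ matrices acts on $V\otimes\CC^m=\bigoplus V_e\otimes\CC^m$. Using orthonormal bases, set
\[Z_\alpha(u)=\det\big(\alpha^+\otimes1-u(\alpha^-\otimes1)\big).\]
We call $u$ \emph{monomial} if each $u_e$ is the product of a unitary diagonal matrix and a permutation matrix.

\begin{prp}\label{prp_glue}
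Let $0<c<1$ and $\varepsilon=c/(4\log(16/c))$. Assume that
\begin{enumerate}
\item[(i)] the compression of $\Theta$ to each $V_e\oplus0$ and each $0\oplus V_e$ has norm at most $\varepsilon$;
\item[(ii)] $\|(1-P)(q\oplus q)P\|_2^2\geq c\rk q$ for every block diagonal orthogonal projection $q$ with $qJq=0$.
\end{enumerate}
Then there are an $m\geq1$ and a monomial $u$ with $|Z_\alpha(u)|\geq3^{-hm}$.
\end{prp}

\subsection{Balancing the metric}
For positive definite block diagonal $g$, put
\[F(g)=\log\det(\alpha^{+*}g\alpha^++\alpha^{-*}g\alpha^-)-\log\det g.\]
The first determinant is that of the compression of $g\oplus g$ to $\cL$.

\begin{lem}\label{lem_cap}
Under (i) and (ii), $F$ attains its minimum, and the minimum is at least $-h$.
\end{lem}

\begin{proof}
By the Cauchy--Binet formula, $F$ is convex along geodesics in the symmetric space of block diagonal metrics. Jacobi's identity for complementary minors and $\cL^\perp=(J\oplus-J)\cL$ give $F(Jg^{-1}J)=F(g)$. The map $g\mapsto Jg^{-1}J$ is an isometric involution, so it fixes the midpoint of $g$ and its image. It therefore suffices to minimize $F$ over the fixed points. These are the $g=e^\xi$ with $\xi$ self-adjoint and $J\xi J=-\xi$. Note that $\tr\xi=0$.

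By (i), every block diagonal $A$ satisfies
\begin{equation}\label{eq_trace}
|\tr(P(A\oplus A))-\tr A|\leq\varepsilon\|A\|_1.
\end{equation}
Jensen's inequality, applied in an eigenbasis of the compression, then gives
\begin{equation}\label{eq_jensen}
F(e^\xi)\geq\tr(P(\xi\oplus\xi))\geq-\varepsilon\|\xi\|_1.
\end{equation}

Next, let $q$ be as in (ii), of rank $\rho$. Let $t_j\in[0,1]$ be the eigenvalues of the compression of $q\oplus q$ to $\cL$. At most $2\rho$ of them are non-zero. By \eqref{eq_trace} and (ii),
\[\Big|\sum t_j-\rho\Big|\leq\varepsilon\rho\qquad\text{and}\qquad\sum t_j(1-t_j)\geq c\rho.\]
Set $\theta=c/16$. Since $\varepsilon\leq c/4$, we get
\begin{align}
\#\{j:t_j\geq\theta\}&\geq\sum(2t_j-t_j^2)-4\theta\rho\geq(1+c/2)\rho,\label{eq_hall1}\\
\#\{j:t_j>1-\theta\}&\leq\sum t_j^2+4\theta\rho\leq\rho.\label{eq_hall2}
\end{align}

For $s>0$, let $q_s$ and $q'_s$ be the spectral projections of $\xi$ for $(s,\infty)$ and $(-\infty,-s)$. Conjugation by $J$ exchanges them. So both are as in (ii), and they have the same rank $\rho(s)$. Let $\mu_1,\dots,\mu_h$ be the eigenvalues of the compression of $e^\xi\oplus e^\xi$ to $\cL$. We have $e^\xi\geq e^sq_s$ and $e^\xi\geq e^{-s}(1-q'_s)$. By the min-max principle, \eqref{eq_hall1} and \eqref{eq_hall2},
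\[\#\{j:\mu_j\geq\theta e^s\}\geq(1+c/2)\rho(s),\qquad\#\{j:\mu_j<\theta e^{-s}\}\leq\rho(s).\]
The integral over $s>0$ of the difference of these two counts is $\sum\log(\mu_j/\theta)$. Also $\int_0^\infty\rho(s)\,ds=\|\xi\|_1/2$. Hence
\[F(e^\xi)\geq\frac c4\|\xi\|_1-h\log\frac{16}c.\]
So the minimum is attained. Since $F(1)=0$, a minimizer has $\|\xi\|_1\leq h/\varepsilon$. Now \eqref{eq_jensen} finishes the proof.
\end{proof}

\subsection{Finding the permutations}

\begin{proof}[Proof of Proposition \ref{prp_glue}]
Let $g$ minimize $F$. Identify $\cL$ with $V$ by any isometry, and put
\[\beta^\pm=g^{1/2}\alpha^\pm(\alpha^{+*}g\alpha^++\alpha^{-*}g\alpha^-)^{-1/2}.\]
Then $\beta^{+*}\beta^++\beta^{-*}\beta^-=1$. The vanishing of the derivative of $F$ at $g$ says that
\begin{equation}\label{eq_crit}
\beta^-\beta^{-*}\text{ and }1-\beta^+\beta^{+*}\text{ have the same diagonal blocks.}
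\end{equation}
Since $g\otimes1$ commutes with $u$, Lemma \ref{lem_cap} gives
\begin{equation}\label{eq_rescale}
|Z_\alpha(u)|=e^{mF(g)/2}|Z_\beta(u)|\geq e^{-hm/2}|Z_\beta(u)|.
\end{equation}

Define an operator on the exterior algebra $\ext V=\bigotimes_e\ext V_e$ by
\[\Omega=\det(\beta^+)\,\ext\big(\beta^-(\beta^+)^{-1}\big).\]
Its entries are polynomials in $\beta^\pm$, so it is also defined when $\beta^+$ is singular. For all $A\in\End(V)$ we have
\begin{align*}
\tr(\ext(A)\,\Omega\Omega^*)&=\det\big(1+(A-1)\beta^-\beta^{-*}\big),\\
\tr(\ext(A)\,\Omega^*\Omega)&=\det\big(1+(A-1)(1-\beta^+\beta^{+*})\big),
\end{align*}
and under $\ext(V\otimes\CC^m)=(\ext V)^{\otimes m}$ we have
\[Z_\beta(-u)=\tr\big(\ext(u)\,\Omega^{\otimes m}\big).\]
For invertible $\beta^+$ these three identities follow from $\tr\ext(A)=\det(1+A)$, and in general they follow by continuity. Taking $A=1$ shows that $\|\Omega\|_2=1$.

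Let $\mathbb G=\prod_{e,j}\GL(\ext^jV_e)$ act on $\End(\ext V)$ by conjugation. If $A$ is block diagonal and equals the identity outside one block $V_e$, then the first two traces agree by \eqref{eq_crit}. The spaces $\ext^jV_e$ are inequivalent irreducible representations of $\GL(V_e)$, so these operators $\ext(A)$ span $\bigoplus_j\End(\ext^jV_e)$. Hence
\[\langle[\xi,\Omega],\Omega\rangle=\tr\xi(\Omega\Omega^*-\Omega^*\Omega)=0\]
for all $\xi$ in the Lie algebra of $\mathbb G$. Let $\Omega_m$ be the orthogonal projection of $\Omega^{\otimes m}$ to the commutant of $\mathbb G$ in $\End((\ext V)^{\otimes m})$. By Theorem \ref{thm_fw}, there is an $m$ with $\|\Omega_m\|_2\geq(4/5)^m$.

We claim that this commutant is the linear span of the $\ext(u)$ with $u$ monomial. The space $\bigotimes_e(\ext V_e)^{\otimes m}$ splits into summands according to the degrees of all its tensor factors. By Schur--Weyl duality, the commutant is spanned by the operators that project to one summand and then permute the $m$ factors, independently for each $e$. The $\ext(u)$ with $u$ diagonal span the projections to the summands. If $u$ consists of permutation matrices, then $\ext(u)$ acts on each summand as the permutation of the factors, up to a sign. This proves the claim.

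In particular $Z_\beta(-u)=\tr(\ext(u)\Omega_m)$ for monomial $u$. The monomial tuples form a compact group, which acts unitarily on a space of dimension $2^{hm}$, and $\Omega_m$ lies in the span of this action. Schur's orthogonality relations therefore give
\[\int|Z_\beta(-u)|^2\,du\geq2^{-hm}\|\Omega_m\|_2^2.\]
By \eqref{eq_rescale}, some monomial $u$ has $|Z_\alpha(u)|\geq(2e)^{-hm/2}(4/5)^m\geq3^{-hm}$.
\end{proof}

\section{Torsion}

\subsection{Models with large determinants}
We first combine Sections \ref{sec_cut} and \ref{sec_glue}. The numbers $\nu_j=\ell_j(M;\ell^2G)/\vol(M)$ are the same for all finite covers $M$ of $M_0$.

\begin{prp}\label{prp_good}
Let $M$ and $S$ be as in Section \ref{sec_cut}. There are a finite cover $M'\to M$ and models $(X',E')$ for $\pi_1M'$, of arbitrarily small defect, such that $H^*(M';E')=0$ and
\[\frac{\ell_j(M';E')}{\vol(M')\dim E'}\geq\nu_j-C\,\frac{\vol(S)}{\vol(M)}\quad\text{for all }j.\]
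\end{prp}

\begin{proof}
Take the polynomial $a$ from Proposition \ref{prp_star}(2). Suppose that the bound $\|a-(J\oplus-J)\|\leq1/2$ holds on some finite-dimensional space $\cH(E)$. Let $Q=q\oplus q$ be a projection that commutes with the $\chi_b$ and has $qJq=0$. Then
\[\|[a,Q]\|_2\geq\|(1-Q)aQ\|_2\geq\|(J\oplus-J)Q\|_2-\tfrac12\|Q\|_2=\tfrac12\|Q\|_2.\]
By the Leibniz rule, $\|[a,Q]\|_2$ is at most a constant depending on $a$ times
\[\|[\Theta,Q]\|_2=\sqrt8\,\|(1-P)QP\|_2.\]
So condition (ii) of Proposition \ref{prp_glue} holds with a constant $c\in(0,1)$ that depends only on the polynomial $a$. In particular, $c$ does not change when the labels are refined.

Let $\varepsilon$ correspond to this $c$. Choose $G'$ so that both parts of Proposition \ref{prp_star} hold. Let $M'$, $W'$ and $S'$ be the corresponding covers, and let $S_e$ be the components of $S'$. Take models $(X_i,E_i)$ for $G'$ from Proposition \ref{prp_models}, and decompose $V(E_i)=\bigoplus V_e$ according to the $S_e$. By Lemma \ref{lem_transfer}(1), applied to $M'$, conditions (i) and (ii) hold for large $i$. Also
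\[h=\dim V(E_i)=|\chi(S')|\dim E_i\]
is positive and at most $C\vol(S')\dim E_i$.

Fix a large $i$. Proposition \ref{prp_glue} gives an $m$ and a monomial $u$ with $|Z_\alpha(u)|\geq3^{-hm}$. Keep its permutations $\pi_e$, and regard its diagonal entries $z_{e,l}$ as variables. Then $Z_\alpha$ is a polynomial of degree at most $\dim V_e$ in $z_{e,l}$, and these degrees add up to $hm$. It is a constant multiple of a rational polynomial, because $E_i$ and the restriction maps in cohomology are defined over $\QQ$. By Lemma \ref{lem_mahler}, there are integers $a_{e,l}$ and a prime $p>i$ such that
\begin{equation}\label{eq_prod}
\prod_{\zeta^p=1,\ \zeta\neq1}|Z_\alpha(u(\zeta))|\geq7^{-hm(p-1)},
\end{equation}
where $u(\zeta)$ is obtained by setting $z_{e,l}=\zeta^{a_{e,l}}$.

Take one copy of $W'$ for each element of $\{1,\dots,m\}\times\ZZ/p$, and glue these copies along $S_e$ by the rule $(l,y)\mapsto(\pi_el,\,y+a_{e,\pi_el})$. This gives a finite cover of $M'$. Its permutation representation is the sum, over all $p$-th roots of unity $\zeta$, of the flat bundles that are trivial on $W'$ and glued by $u(\zeta)$. Let $U_i$ be the sum over $\zeta\neq1$. Its orthogonal complement is spanned by the indicator functions of the sets $\{l\}\times\ZZ/p$. So $U_i$ is a model of defect $(1+\log p)/p$.

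The models $E'_i=E_i\otimes U_i$ have defects tending to $0$. Their normalized characters are bounded in absolute value by those of $E_i$, and on chamber stabilizers they are multiples of $E_i$. So Lemma \ref{lem_transfer} applies to them. Their gluing determinant is the product in \eqref{eq_prod}, so
\[\log Z(E'_i)\geq-C\vol(S')\dim E'_i.\]
Since $\vol(S')/\vol(M')=\vol(S)/\vol(M)$, the proposition follows from parts (2) and (3) of Lemma \ref{lem_transfer}.
\end{proof}

\subsection{From models to covers}

\begin{prp}\label{prp_cover}
Let $\delta>0$. Every connected finite cover of $M_0$ has a connected finite cover $N$ with $\inj(N)\geq1/\delta$ such that, for all $j$,
\[|\ell_j(N)-\nu_j\vol(N)|+b_j(N)+\log\hgt(\ker\Delta_j)\leq\delta\vol(N).\]
\end{prp}

\begin{proof}
Let $\gamma=\delta/(4n+5)$. By residual finiteness and Lemma \ref{lem_usc}, we may pass to a cover all of whose finite covers $N$ satisfy $\inj(N)\geq1/\delta$ and
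\begin{equation}\label{eq_upper}
\ell_j(N)\leq(\nu_j+\gamma)\vol(N).
\end{equation}
Any component of the preimage of $S_0$ in this cover is non-separating. Let $M$ be a cyclic cover dual to such a component, and let $S$ be a single lift of it. If the degree is large, the error term in Proposition \ref{prp_good} is at most $\gamma$.

Take $M'$ and $(X',E')$ from that proposition, with defect $\eta$. Let $\widehat N\to M'$ be the cover with fibre $X'$, which may be disconnected. Its cochain complex splits orthogonally, and over $\QQ$, as
\[C^*(\widehat N)=C^*(M';E')\oplus C^*(M';E'^\perp).\]
By \eqref{eq_height}, the second summand contributes a non-negative amount to each $\ell_j$. So for small $\eta$,
\begin{equation}\label{eq_lower}
\ell_j(\widehat N)\geq(\nu_j-2\gamma)\vol(\widehat N).
\end{equation}
The first summand is acyclic, so $\ker\Delta_j$ lies in the second. By \eqref{eq_defect}, the dimension and the logarithmic height of the second summand are at most $C\eta\vol(\widehat N)$. As $\|\Delta_j\|\leq C$, it follows from \eqref{eq_height} that for small $\eta$,
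\begin{equation}\label{eq_small}
b_j(\widehat N)+\log\hgt(\ker\Delta_j)\leq\gamma\vol(\widehat N).
\end{equation}

For a component $N$ of $\widehat N$, consider the quantity
\[\sum_{j=0}^n\Big(\big[(\nu_j+\gamma)\vol(N)-\ell_j(N)\big]+b_j(N)+\log\hgt(\ker\Delta_j)\Big).\]
All its terms are non-negative by \eqref{eq_upper}, and they are additive over components. By \eqref{eq_lower} and \eqref{eq_small}, the total over all components is at most $4(n+1)\gamma\vol(\widehat N)$. So for some component the quantity is at most $4(n+1)\gamma\vol(N)$. This component has the required properties.
\end{proof}

\subsection{The tower}

\begin{proof}[Proof of Theorems \ref{thm_hom} and \ref{thm_an}]
Starting from $M_0$, let $M_i$ be the cover of $M_{i-1}$ given by Proposition \ref{prp_cover} with $\delta=1/i$. Then $\inj(M_i)\to\infty$ and $\ell_j(M_i)/\vol(M_i)\to\nu_j$ for all $j$. This is the statement on determinants in Theorem \ref{thm_an}.

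By \eqref{eq_l2}, it follows that $\tau(M_i)/\vol(M_i)\to c_n$. By \eqref{eq_regbound}, we have $\log R^c_j(M_i)=o(\vol(M_i))$. Theorem \ref{thm_hom} now follows from \eqref{eq_reg}.

The uniform bounds on the Whitney map give
\[|\log R_j(M_i)-\log R^c_j(M_i)|\leq Cb_j(M_i)=o(\vol(M_i)),\]
so the regulators $R_j$ are negligible too. Finally, the Cheeger--M\"uller theorem \cite{Che,Mul} states that
\[\log T_{\rm an}(M_i)=\sum_j(-1)^j\big(\log|H_j(M_i,\ZZ)_\tors|-\log R_j(M_i)\big).\]
Hence $\log T_{\rm an}(M_i)/\vol(M_i)\to(-1)^kc_n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The terms with $j\not\equiv k\pmod 2$ in Theorem \ref{thm_hom} are non-positive. For $n=5$, the groups $H_0$ and $H_4$ of a closed oriented manifold are torsion-free, so only $H_2$ remains.
\end{proof}

\end{document}
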